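\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\newcommand{\eps}{\varepsilon}
\newcommand{\chis}{\chi^*}
\newcommand{\gas}{Gy\'arf\'as--Sumner}
\newcommand{\erh}{Erd\H{o}s--Hajnal}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}

\begin{document}
\title{A quasi-polynomial Gy\'arf\'as--Sumner theorem for fractional colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every forest $T$, the fractional chromatic number of a graph with no induced copy of $T$ is at most quasi-polynomial in its clique number. In Ramsey terms, if $T$ is a tree of radius $r$ then every such graph $G$ has at most $\alpha(G)\,\omega(G)^{O((\log\omega(G))^r)}$ vertices. In particular, these graphs have stable sets of linear size when their clique number is bounded. One step of the proof shows that their Hall ratio is attained, up to a factor polynomial in the clique number, in the neighbourhood of a single vertex.
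\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Graphs in this paper are finite and simple, and logarithms are binary. We write $\abs G$, $\omega(G)$, $\alpha(G)$ and $\chi(G)$ for the number of vertices, the clique number, the stability number and the chromatic number of a graph $G$. We say that $G$ is \emph{$T$-free} if none of its induced subgraphs is isomorphic to $T$. The following conjecture of Gy\'arf\'as~\cite{gya75} and Sumner~\cite{sum} is a central problem of $\chi$-boundedness (see the survey~\cite{survey}).

\begin{conjecture}[\gas]\label{conj:gs}
For every forest $T$, the chromatic number of $T$-free graphs is bounded by a function of their clique number.
\end{conjecture}

The conjecture is known for some families of trees, including paths~\cite{gya87}, trees of radius two~\cite{kp} and subdivided stars~\cite{scott}, mostly with bounds that are exponential or worse. Much recent work asks how slowly the bounding function can grow, and in particular whether it can be polynomial.

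One way to approach these questions is through the \emph{fractional chromatic number} $\chis(G)$. This is the least total weight of a nonnegative weighting of the stable sets of $G$ in which the sets containing each vertex have total weight at least one. Nguyen~\cite{frac} proved that $\chis$ is polynomially bounded by $\omega$ for graphs with no induced five-vertex path $P_5$, and proposed the study of such bounds for other forests. We prove a quasi-polynomial bound for all of them.

\begin{theorem}\label{thm:frac}
For every forest $T$, there exists $d\ge1$ such that every non-null $T$-free graph $G$ satisfies
\[\chis(G)\le\omega(G)^{d(\log\omega(G))^d}.\]
\end{theorem}

No bound in terms of $\omega(G)$ holds if $T$ contains a cycle, by Erd\H os' construction of graphs with large girth and no large stable set~\cite{erdos}. We derive Theorem~\ref{thm:frac} from the following Ramsey-type statement.

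\begin{theorem}\label{thm:ramsey}
For every tree $T$ of radius $r\ge1$, there exists $C\ge1$ such that every non-null $T$-free graph $G$ satisfies
\[\abs G\le\alpha(G)\cdot\omega(G)^{C(\log\omega(G))^r}.\]
\end{theorem}

\subsection{Background and discussion}
Conjecture~\ref{conj:gs} predicts that $T$-free graphs of bounded clique number have stable sets of linear size. This consequence has itself been an open problem~\cite{nss,frac,poly}. Nguyen, Scott and Seymour~\cite{nss} found stable sets of size $\abs G^{1-o(1)}$. Bierbaumer and Buci\'c~\cite{bb} recently improved this by showing that $\chi(G)\le C_{T,k}(\log\abs G)^{14k}$ for all $T$-free graphs $G$ with $\omega(G)\le k$ and $\abs G\ge2$. Theorem~\ref{thm:ramsey} gives stable sets of linear size, and the constant depends only quasi-polynomially on the clique number.

Bounds of this strength were known for few forests. Scott, Seymour and Spirkl~\cite{sss} proved a quasi-polynomial bound on $\chi$ for $P_5$-free graphs, and Nguyen~\cite{poly} made it polynomial. Huang, Zhou and Zhou~\cite{p6} proved a quasi-polynomial bound for $P_6$-free graphs. For longer paths the best bounds on $\chi$ that we have found in the literature are exponential~\cite{oum}, although all paths are now known to have the \erh{} property~\cite{ehpaths1,ehpaths2}.

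The \emph{Hall ratio} $\rho(G)$ is the maximum of $\abs F/\alpha(F)$ over the non-null induced subgraphs $F$ of $G$, and is $0$ if $G$ is null. Thus $\rho(G)\le\chis(G)\le\chi(G)$, and Theorem~\ref{thm:ramsey} says that $\rho(G)\le\omega(G)^{C(\log\omega(G))^r}$. We pass from $\rho$ to $\chis$ by the blow-up argument of~\cite{frac}.

\begin{proof}[Proof of Theorem~\ref{thm:frac}, assuming Theorem~\ref{thm:ramsey}]
Take a tree with at least two vertices that contains $T$ as an induced subgraph, and attach a new leaf to each of its vertices. In the resulting tree $T'$, no two vertices have the same neighbourhood. Let $G$ be non-null and $T$-free. Linear programming duality gives nonnegative integer weights on $V(G)$, not all zero, whose sum is $\chis(G)$ times the maximum weight of a stable set. Replace each vertex by a stable set of twins whose size is its weight. The new graph $J$ is $T'$-free and has $\omega(J)\le\omega(G)$ and $\abs J/\alpha(J)=\chis(G)$. The result follows from Theorem~\ref{thm:ramsey} applied to $T'$ and $J$.
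\end{proof}

Removing maximum stable sets one after another shows that $\chi(G)\le1+\rho(G)\log\abs G$. So Theorem~\ref{thm:ramsey} has the following consequences.

\begin{corollary}\label{cor}
Let $T$ be a tree of radius $r\ge1$ and let $\eps>0$. There exist $C,\delta>0$ such that for every non-null $T$-free graph $G$:
\begin{itemize}
\item $\chi(G)\le1+\omega(G)^{C(\log\omega(G))^r}\log\abs G$; and
\item either $\alpha(G)\ge\abs G^{1-\eps}$ or $\omega(G)\ge2^{\delta(\log\abs G)^{1/(r+1)}}$.
\end{itemize}
\end{corollary}

The first statement replaces the exponent $14k$ in~\cite{bb} by $1$. The second improves the result of~\cite{nss}, in which the clique has size $\delta\log\log\abs G$. We have not removed the factor $\log\abs G$ from the first statement, so this paper does not prove Conjecture~\ref{conj:gs}. We also do not know whether the exponent $r$ in Theorem~\ref{thm:ramsey} can be replaced by an absolute constant.

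The first half of our proof gives a local-to-global theorem with a polynomial loss, which may be useful elsewhere.

\begin{theorem}\label{thm:local}
For every forest $T$, there exists $b\ge1$ such that every $T$-free graph $G$ with $\omega(G)\ge2$ has a vertex whose neighbourhood induces a subgraph of Hall ratio at least $\omega(G)^{-b}\rho(G)$.
\end{theorem}

\section{Notation and some proof ideas}\label{sec:sketch}
Let $[k]:=\{1,\ldots,k\}$. For a vertex $v$ of a graph $G$, let $N(v)$ be its set of neighbours and let $N[v]:=N(v)\cup\{v\}$. Two disjoint sets are \emph{complete} to each other if all edges between them are present. A \emph{copy} of a graph always means an induced copy. For $X\subseteq V(G)$ we write $\alpha(X),\omega(X),\rho(X)$ for the parameters of $G[X]$, and we put $\psi(X):=\abs X/\alpha(X)$ if $X\ne\emptyset$. We use the following facts without comment:
\begin{itemize}
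\item if $Y\subseteq X$ then $\rho(Y)\le\rho(X)\le\abs X$ and $\abs Y\le\rho(Y)\alpha(X)$; and
\item $\rho(X\cup Y)\le\rho(X)+\rho(Y)$ for all $X,Y\subseteq V(G)$.
\end{itemize}

As in~\cite{sss}, the quasi-polynomial bound comes from repeatedly halving the clique number.

\begin{theorem}\label{thm:halve}
For every tree $T$ of radius $r\ge1$, there exists $C\ge1$ such that every $T$-free graph $G$ with $w:=\omega(G)\ge2$ has a set $X\subseteq V(G)$ with $\omega(X)\le w/2$ and $\rho(X)\ge2^{-C(\log w)^r}\rho(G)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}, assuming Theorem~\ref{thm:halve}]
We show that $\log\rho(G)\le C(\log w)^{r+1}$ by induction on $w:=\omega(G)$. This is clear if $w=1$. If $w\ge2$, then Theorem~\ref{thm:halve} and the inductive hypothesis give
\[\log\rho(G)\le C(\log w)^r+C(\log w-1)^{r+1}\le C(\log w)^{r+1}.\qedhere\]
\end{proof}

The proof of Theorem~\ref{thm:halve} has three steps.

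In Section~\ref{sec:local} we prove Theorem~\ref{thm:local}. Let $x$ be a vertex of maximum degree and let $A=N(x)$. If many copies of some rooted tree have their roots in $A$ and do not interfere with each other, then $x$ joins them into a larger tree. If not, then we can destroy the copies rooted in most of $A$ by deleting $O(\abs A)$ vertices. Repeating this gives a subgraph of linear size, partitioned into an ordered list of subsets of neighbourhoods, in which every tree whose root comes first can be enlarged. The root of the enlarged tree need not come first in any order chosen in advance. We therefore run the process many times on nested subgraphs, and keep track of trees whose root comes first in a constant fraction of the resulting orders.

Keeping a set while discarding a proportional one is the strategy of~\cite{nss,bb}. The alternative between extending a tree and finding a small cut, and the random selection of parts, have counterparts in~\cite{bb}. Trees whose root is extreme in an order, and the device of moving the root, are used by Chudnovsky, Scott, Seymour and Spirkl~\cite{pp1}. Working with many orders at once is what frees us from regularising the degrees, which costs logarithmic factors in~\cite{bb}.

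Iterating Theorem~\ref{thm:local} only gives $\rho(G)\le\omega(G)^{O(\omega(G))}$, because passing to a neighbourhood may lower the clique number by just one. In Section~\ref{sec:branch} we use it differently. We find a vertex at which an induced path of length $r$ can be started and then continued, at every step, within a set of large Hall ratio. This is a branching form of the path argument of Gy\'arf\'as~\cite{gya87}. To make such paths longer we look for a new first vertex in a large clique. Each time this fails, we shrink by a constant factor the largest clique that is complete to a set of large Hall ratio. So it fails only $O(\log\omega(G))$ times.

Finally, if Theorem~\ref{thm:halve} is false for $G$ then no two sets of large Hall ratio are nearly complete to each other. In Section~\ref{sec:embed} we use this to avoid the edges between different branches, and embed $T$ greedily in the manner of Erd\H os and Hajnal~\cite{eh}.

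\section{Finding a neighbourhood of large Hall ratio}\label{sec:local}
We begin with a sampling lemma.

\begin{lemma}\label{lem:sample}
Let $k,m\ge1$ and let $V$ be a finite set. For each $v\in V$, let $L(v),F(v)$ be disjoint sets with $\abs{L(v)}\le m$ and $\abs{F(v)}\le k$. Then there exists $U\subseteq V$ with $\abs U\ge\frac12(2k)^{-m}\abs V$ such that $L(u)\cap F(v)=\emptyset$ for all $u,v\in U$.
\end{lemma}
\begin{proof}
Select each element of $\bigcup_v(L(v)\cup F(v))$ independently with probability $1/(2k)$. Let $U$ be the set of $v\in V$ such that all of $L(v)$ and none of $F(v)$ is selected. Each $v$ belongs to $U$ with probability at least $\frac12(2k)^{-m}$, and the lemma follows.
\end{proof}

We will grow \emph{binomial trees}. The rooted tree $B_0$ is a single vertex, and $B_{n+1}$ is obtained from two disjoint copies of $B_n$ by joining their roots and taking one of them as the root. Equivalently, $B_n$ is obtained by joining a new root to the roots of $B_0,\ldots,B_{n-1}$. For $i\le n$, the tree $B_n$ contains a copy of $B_i$ with the same root. By induction on height, every rooted tree has a copy in some $B_N$ with the same root; and so every forest has a copy in some $B_N$.

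\begin{lemma}\label{lem:join}
Let $x$ be a vertex of a graph $G$, and let $T_0,\ldots,T_n$ be disjoint copies of $B_n$ in $G\setminus x$ with roots $a_0,\ldots,a_n$. Suppose that $a_i$ is the unique neighbour of $x$ in $T_i$ for each $i$, and that every edge between two of these copies joins their roots. Then there is a nonempty $R\subseteq\{x,a_0,\ldots,a_n\}$ such that every vertex of $R$ is the root of a copy of $B_{n+1}$ in $G[S]$, where $S:=R\cup\bigcup_{a_i\in R}V(T_i)$.
\end{lemma}
\begin{proof}
If some $a_i,a_j$ are adjacent, take $R:=\{a_i,a_j\}$. Otherwise take $R:=\{x,a_0,\ldots,a_n\}$; then $G[S]$ is a tree. Since $T_i$ contains a copy of $B_i$ rooted at $a_i$, the vertex $x$ is the root of a copy of $B_{n+1}$. Similarly, for each $i$, there is a copy of $B_n$ rooted at $x$ and disjoint from $T_i$. Together with $T_i$ it forms a copy of $B_{n+1}$ rooted at $a_i$. This proves Lemma~\ref{lem:join}.
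\end{proof}

Let $G$ be a graph, let $U\subseteq V(G)$, and let $\pi_0,\ldots,\pi_j$ be integer-valued functions defined on $U$. A \emph{label} is a pair $(i,z)$ of integers with $0\le i\le j$, and $v\in U$ \emph{carries} this label if $\pi_i(v)=z$. Let $L(v)$ be the set of labels carried by $v$. For $n\ge0$ and $I\subseteq[j]$, an \emph{$(n,I)$-tree} (with respect to $\pi_0,\ldots,\pi_j$) is a copy of $B_n$ in $G[U]$ such that:
\begin{itemize}
\item no two of its vertices share a label; and
\item for each $i\in I$, the root is its vertex with the least value of $\pi_i$.
\end{itemize}
A function on $U$ is \emph{local} if each of its fibres is contained in the neighbourhood of some vertex of $G$. The next lemma is one run of the process described in Section~\ref{sec:sketch}.

\begin{lemma}\label{lem:stage}
For all integers $N,m\ge1$, there exists $c>0$ with the following property. Let $G$ be a graph, let $U\subseteq V(G)$, and let $\pi_0,\ldots,\pi_{m-1}$ be integer-valued functions on $U$ with $\pi_0$ injective. Then there exists $U'\subseteq U$ with $\abs{U'}\ge c\abs U$ such that either:
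\begin{itemize}
\item the ends of every edge of $G[U']$ share a label; or
\item there is a local function $\pi_m$ on $U'$ such that the following holds whenever $0\le n<N$ and $I\subseteq[m-1]$. If $G[U']$ contains an $(n,I\cup\{m\})$-tree with respect to $\pi_0,\ldots,\pi_m$, then $G[U]$ contains an $(n+1,J)$-tree with respect to $\pi_0,\ldots,\pi_{m-1}$, for some $J\subseteq I$ with $\abs J\ge\abs I/(N+1)$.
\end{itemize}
\end{lemma}
\begin{proof}
In this proof, labels and $(n,I)$-trees refer to $\pi_0,\ldots,\pi_{m-1}$ unless we say otherwise; so each vertex carries $m$ labels. Call a pair $(n,I)$ with $0\le n<N$ and $I\subseteq[m-1]$ \emph{bad} if $G[U]$ contains no $(n+1,J)$-tree with $J\subseteq I$ and $\abs J\ge\abs I/(N+1)$. Let
\[s:=N2^N,\quad p:=N2^m,\quad g:=4mps,\quad k:=2mg,\quad \ell:=2gmk+ps(k+m).\]
There are at most $p$ bad pairs.

For $v\in W\subseteq U$, let $d_W(v)$ be the minimum, over all sets $F$ of at most $k$ labels, of the number of neighbours of $v$ in $W$ that carry no label in $F$. Let $\Delta(W):=\max_{v\in W}d_W(v)$, with $\Delta(\emptyset):=0$.

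\begin{claim}\label{claim:step}
Let $W\subseteq U$ with $\Delta:=\Delta(W)\ge g$. Then there are sets $A',E\subseteq W$ and a set $F$ of at most $\ell$ labels such that:
\begin{itemize}
\item $A'$ lies in the neighbourhood of a vertex, $\abs{A'}\ge\Delta/2$, and $\abs E\le\ell\Delta$; and
\item for each bad pair $(n,I)$, every $(n,I)$-tree in $G[W]$ with root in $A'$ has a non-root vertex that belongs to $E$ or carries a label in $F$.
\end{itemize}
\end{claim}
\begin{subproof}
Let $x\in W$ with $d_W(x)=\Delta$. Choose $A\subseteq N(x)\cap W$ maximal such that $\abs A\le\Delta$ and each label is carried by at most $\Delta/g$ vertices of $A$. Since $\lfloor\Delta/g\rfloor\ge\Delta/(2g)$, at most $2mg=k$ labels are carried by exactly $\lfloor\Delta/g\rfloor$ vertices of $A$. If $\abs A<\Delta$, then every neighbour of $x$ in $W\setminus A$ carries one of these labels, and so $d_W(x)<\Delta$, a contradiction. Hence $\abs A=\Delta$.

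Say that $Z\subseteq W$ is \emph{$t$-thin} if there is a set of at most $t$ labels such that all but at most $t\Delta$ vertices of $Z$ carry one of them. The union of a $t$-thin set and a $t'$-thin set is $(t+t')$-thin. For $y\in W$, let $Z_y$ be the set of vertices of $W$ that are adjacent to $y$ or share a label with $y$. Since $d_W(y)\le\Delta$, the set $Z_y$ is $(k+m)$-thin.

Let $D$ be the set of vertices of $W$ with more than $\Delta/g$ neighbours in $A$. We show that $D$ is $2gmk$-thin. For each $a\in A$, fix a set $F_a$ of at most $k$ labels and a set $E_a$ of at most $\Delta$ vertices such that every neighbour of $a$ in $W\setminus E_a$ carries a label in $F_a$. Call a label \emph{popular} if it lies in $F_a$ for more than $\Delta/(2gm)$ vertices $a\in A$; at most $2gmk$ labels are popular. If $y\in D$ carries no popular label, then $L(y)$ meets $F_a$ for at most $\Delta/(2g)$ vertices $a$, and so $y\in E_a$ for more than $\Delta/(2g)$ vertices $a$. Since $\sum_a\abs{E_a}\le\Delta^2$, there are at most $2g\Delta$ such $y$. Thus $D$ is $2gmk$-thin.

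Now fix a bad pair $(n,I)$. We choose $(n,I)$-trees $T_0,T_1,\ldots$ in $G[W]$ for as long as possible, subject to the following rules, where $H_j:=\{x\}\cup V(T_0)\cup\cdots\cup V(T_{j-1})$:
\begin{enumerate}[label=(\roman*)]
\item the root of $T_j$ lies in $A$, shares no label with a vertex of $H_j$, and is adjacent to no non-root vertex of $T_0,\ldots,T_{j-1}$;
\item no non-root vertex of $T_j$ lies in $D\cup\bigcup_{y\in H_j}Z_y$.
\end{enumerate}
Suppose that we obtain $T_0,\ldots,T_n$. These trees are disjoint and avoid $x$, no two vertices of $H_{n+1}$ share a label, and Lemma~\ref{lem:join} applies; let $R,S$ be as in that lemma. For each $i\in I$, the vertex of $S$ with the least value of $\pi_i$ belongs to $R$. Since $\abs R\le n+2\le N+1$, it is the same vertex for all $i$ in some $J\subseteq I$ with $\abs J\ge\abs I/(N+1)$. This vertex is the root of an $(n+1,J)$-tree, which is impossible as $(n,I)$ is bad.

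So for some $j\le n$ there is no choice of $T_j$. Write $H(n,I):=H_j$; this set has at most $1+n2^n\le s$ vertices. Let $A(n,I)$ be the set of vertices of $A$ that (i) forbids as the root of $T_j$. The non-root vertices of $T_0,\ldots,T_{j-1}$ are not in $D$, and so
\[\abs{A(n,I)}\le s(m+1)\Delta/g\le\Delta/(2p).\]
Let $A'$ be obtained from $A$ by deleting $A(n,I)$ for all bad pairs $(n,I)$; then $\abs{A'}\ge\Delta/2$. Let $Z$ be the union of $D$ and the sets $Z_y$, over all bad pairs $(n,I)$ and all $y\in H(n,I)$. For each bad pair $(n,I)$, every $(n,I)$-tree in $G[W]$ with root in $A'$ must violate (ii), and so has a non-root vertex in $Z$. Since $Z$ is $\ell$-thin, this proves Claim~\ref{claim:step}.
\end{subproof}

Start with $W:=U$. While $\Delta(W)\ge g$, apply Claim~\ref{claim:step} and delete $A'\cup E$ from $W$. Write $W_i$ for the set to which the claim is applied in the $i$th round, and $A_i',E_i,F_i$ for the sets it provides.

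Suppose that $\abs W\ge\abs U/2$ when the process stops. Since $\Delta(W)<g$, for each $v\in W$ there is a set of at most $k+g$ labels such that every neighbour of $v$ in $W$ carries one of them. Let $F(v)$ consist of those labels in this set that are not in $L(v)$. Lemma~\ref{lem:sample} then gives $U'\subseteq W$ with $\abs{U'}\ge\frac14(2k+2g)^{-m}\abs U$ satisfying the first outcome.

So we may assume that at least $\abs U/2$ vertices are deleted. Since $\abs{E_i}\le2\ell\abs{A_i'}$, the disjoint sets $A_1',A_2',\ldots$ contain at least $\abs U/(4\ell+2)$ vertices in total. For $v\in A_i'$, let $\pi_m(v):=i$ and $F(v):=F_i\setminus L(v)$. Then $\pi_m$ is local. Lemma~\ref{lem:sample} gives $U'\subseteq\bigcup_iA_i'$ with $\abs{U'}\ge(2\ell)^{-m}\abs U/(8\ell+4)$ such that $L(u)\cap F(v)=\emptyset$ for all $u,v\in U'$.

It remains to check that if $(n,I)$ is bad then $G[U']$ contains no $(n,I\cup\{m\})$-tree with respect to $\pi_0,\ldots,\pi_m$. Suppose that there is one, with root $a\in A_i'$. Its other vertices have larger values of $\pi_m$, so they lie in $W_i\setminus E_i$. It is an $(n,I)$-tree in $G[W_i]$, and hence one of its non-root vertices $y$ carries a label in $F_i$. Since $y$ and $a$ share no label, this label lies in $L(y)\cap F(a)$, a contradiction. This proves Lemma~\ref{lem:stage}.
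\end{proof}

Iterating this lemma gives a structural result in which the clique number plays no role.

\begin{lemma}\label{lem:cover}
For every forest $T$, there exist $c>0$ and $M\ge1$ such that for every $T$-free graph $G$, there are a set $U\subseteq V(G)$ with $\abs U\ge c\abs G$ and at most $M$ local functions on $U$, such that the ends of every edge of $G[U]$ agree on at least one of these functions.
\end{lemma}
\begin{proof}
Choose $N\ge1$ such that $B_N$ contains a copy of $T$, and let $M:=(N+2)^N$. We may assume that $G$ is non-null. Let $U_0:=V(G)$, and let $\pi_0$ be an injective function on $U_0$. For $m=1,\ldots,M$ in turn, apply Lemma~\ref{lem:stage} to $U_{m-1}$ and $\pi_0,\ldots,\pi_{m-1}$, and call the resulting set $U_m$. If the first outcome ever holds then we are done, since adjacent vertices cannot agree on $\pi_0$. So suppose that the second outcome holds each time. We obtain nonempty sets $U_0\supseteq\cdots\supseteq U_M$ and functions $\pi_1,\ldots,\pi_M$.

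We claim that for $0\le n\le N$ there exists $I\subseteq[M]$ with $\abs I\ge(N+2)^{N-n}$ such that, for $m:=\max I$, the graph $G[U_m]$ contains an $(n,I)$-tree with respect to $\pi_0,\ldots,\pi_m$. For $n=0$, take $I=[M]$ and any vertex of $U_M$. Given such a tree with $n<N$, the choice of $\pi_m$ yields an $(n+1,J)$-tree in $G[U_{m-1}]$ with respect to $\pi_0,\ldots,\pi_{m-1}$, where $J\subseteq I\setminus\{m\}$ and
\[\abs J\ge\frac{(N+2)^{N-n}-1}{N+1}\ge(N+2)^{N-n-1}.\]
Since $U_{m-1}\subseteq U_{\max J}$, the claim holds for $n+1$. But the case $n=N$ gives a copy of $B_N$ in $G$, a contradiction. This proves Lemma~\ref{lem:cover}.
\end{proof}

Next we reduce the number of functions to one, at a cost polynomial in the clique number.

\begin{lemma}\label{lem:one}
For every forest $T$ and integer $m\ge1$, there exists $a\ge1$ with the following property. Let $G$ be a $T$-free graph, let $w\ge\max(2,\omega(G))$ be an integer, and let $\pi_1,\ldots,\pi_m$ be functions on $V(G)$ such that the ends of every edge agree on at least one of them. Then there exist $i\in[m]$ and $U\subseteq V(G)$ with $\abs U\ge w^{-a}\abs G$ such that the ends of every edge of $G[U]$ agree on $\pi_i$.
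\end{lemma}
\begin{proof}
By enlarging $T$ we may assume that it is a tree. Let $n:=\abs T$ and $k:=w^{2n}+mn$. The \emph{pattern} of an edge is the nonempty set of all $i\in[m]$ such that its ends agree on $\pi_i$. If at most one of the patterns occurring in $G$ is minimal under inclusion, then we can take $U=V(G)$. So let $P,P'$ be distinct minimal patterns; neither is $[m]$. We will find a set of at least $\frac14(2mk)^{-m}\abs G$ vertices in which one of $P,P'$ does not occur. The lemma follows by doing this at most $2^m$ times.

Say that $v$ is \emph{$P$-wide} in $X\subseteq V(G)$ if it is joined by edges with pattern $P$ to $k$ vertices of $X$, no two of which agree on any $\pi_i$ with $i\notin P$. Define \emph{$P'$-wide} in the same way.

\begin{claim}\label{claim:wide}
Every nonempty $X\subseteq V(G)$ contains a vertex that is not $P$-wide in $X$ or not $P'$-wide in $X$.
\end{claim}
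\begin{subproof}
Suppose not. We root $T$ and embed it in $X$ from the root down, choosing all the children of a vertex at once. Let $v$ be an embedded vertex of even depth whose children are to be chosen, and take $k$ neighbours witnessing that $v$ is $P$-wide in $X$. Discard those that agree with an already embedded vertex on some $\pi_i$ with $i\notin P$; there are at most $mn$ of these. At least $w^{2n}\ge\binom{w+n-1}{n-1}$ neighbours remain, so by the Erd\H os--Szekeres bound~\cite{es} they include a stable set of size $n$. We choose the children of $v$ from this set. At vertices of odd depth we do the same with $P'$.

The embedded vertices are distinct, since $P,P'\ne[m]$. Moreover, if two of them agree on $\pi_i$, then $i$ belongs to the pattern of every edge of the path of $T$ between them. This follows by induction: if a new child of $v$ agrees on $\pi_i$ with a sibling or an earlier vertex, then $i$ is in the pattern used at $v$, and so the child agrees with $v$ on $\pi_i$.

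Siblings are nonadjacent in $G$ by construction. For any other two vertices that are nonadjacent in $T$, the path between them has edges with both patterns $P$ and $P'$. An edge of $G$ joining them would have its pattern contained in $P\cap P'$, contrary to the minimality of $P$. So we have a copy of $T$, a contradiction. This proves Claim~\ref{claim:wide}.
\end{subproof}

By Claim~\ref{claim:wide}, we can order $V(G)$ so that each vertex fails to be $P$-wide or fails to be $P'$-wide in the set of later vertices. By symmetry, we may assume that the set $V$ of vertices that fail for $P$ has size at least $\abs G/2$. For $v\in V$, consider the later vertices joined to $v$ by edges with pattern $P$, and take a maximal set $K_v$ of them in which no two agree on any $\pi_i$ with $i\notin P$. Let
\[L(v):=\{(i,\pi_i(v)):i\in[m]\},\qquad F(v):=\{(i,\pi_i(u)):u\in K_v,\ i\in[m]\setminus P\}.\]
These sets are disjoint, and $\abs{F(v)}\le mk$. By maximality, $L(u)$ meets $F(v)$ for every later vertex $u$ joined to $v$ by an edge with pattern $P$. So the subset of $V$ given by Lemma~\ref{lem:sample} contains no edge with pattern $P$. This proves Lemma~\ref{lem:one}.
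\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $w:=\omega(G)\ge2$ and $q:=\max_v\rho(N(v))\ge1$, and choose $X\subseteq V(G)$ with $\psi(X)=\rho(G)$. Apply Lemma~\ref{lem:cover} to $G[X]$, and then apply Lemma~\ref{lem:one} to the resulting subgraph if it has an edge. For some $b$ depending only on $T$, we obtain $U\subseteq X$ with $\abs U\ge w^{-b}\abs X$ such that each component of $G[U]$ is a single vertex or lies in a fibre of a local function. Each component therefore has Hall ratio at most $q$, and so $\abs U\le q\,\alpha(U)\le q\,\alpha(X)$. Hence $\rho(G)=\psi(X)\le w^bq$. This proves Theorem~\ref{thm:local}.
\end{proof}

\section{Obtaining branching vertices}\label{sec:branch}
Let $G$ be a graph, let $v\in V(G)$ and $X\subseteq V(G)$, and let $t>0$; we do not require that $v\in X$. We define what it means for $v$ to be \emph{$(h,t)$-branching in $X$} by recursion on $h$. Every vertex is $(0,t)$-branching in every set. For $h\ge1$, let
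\[\Sigma_{h,t}(v,X):=\{u\in N(v)\cap X:\ u\text{ is $(h-1,t)$-branching in }X\setminus N[v]\},\]
and say that $v$ is $(h,t)$-branching in $X$ if $\rho(\Sigma_{h,t}(v,X))\ge t$. This property is preserved when $X$ is enlarged or $t$ is decreased.

The first lemma says that if few vertices of $X$ have many neighbours in a set $Q$, then branching in $X$ survives the deletion of the neighbourhood of almost any one vertex of $Q$.

\begin{lemma}\label{lem:survive}
Let $G$ be a graph, let $Q,X\subseteq V(G)$, let $m\ge0$, and let $t,\tau>0$ with $\tau\ge\abs Qt$. Suppose that $\rho(\{u\in X:\abs{N[u]\cap Q}>m\})<\tau$. If $v$ is $(h,2\tau)$-branching in $X$, then for all but at most $hm$ vertices $x\in Q$, $v$ is $(h,t)$-branching in $X\setminus N[x]$.
\end{lemma}
\begin{proof}
We use induction on $h$, the case $h=0$ being trivial. Let $Q'$ be the set of $x\in Q$ for which the conclusion fails; so $\rho(\Sigma_{h,t}(v,X\setminus N[x]))<t$ for each $x\in Q'$. Since $\rho(\Sigma_{h,2\tau}(v,X))\ge\tau+\abs Qt$, there exists $u\in\Sigma_{h,2\tau}(v,X)$ such that $\abs{N[u]\cap Q}\le m$ and $u\notin\Sigma_{h,t}(v,X\setminus N[x])$ for all $x\in Q'$. Thus $u$ is $(h-1,2\tau)$-branching in $X\setminus N[v]$, but for each $x\in Q'\setminus N[u]$ it is not $(h-1,t)$-branching in $(X\setminus N[v])\setminus N[x]$. By induction $\abs{Q'\setminus N[u]}\le(h-1)m$, and so $\abs{Q'}\le hm$. This proves Lemma~\ref{lem:survive}.
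\end{proof}

Our aim is to find a branching vertex in every set of large Hall ratio. For the induction we need one vertex that works for most members of a given family of subsets.

\begin{lemma}\label{lem:branch}
For every forest $T$, integer $h\ge1$ and $\eta\in(0,\frac12]$, there exists $C\ge1$ with the following property. Let $G$ be a $T$-free graph, let $w\ge\max(2,\omega(G))$ be an integer, and let $t\ge1$. Let $X\subseteq V(G)$ with $\rho(X)\ge2^{C(\log w)^h}t$, and let $X_1,\ldots,X_k\subseteq X$ where $1\le k\le w$. Then there exist $v\in X$ and $Y\subseteq X$ with $\rho(Y)\ge t$ such that for all but at most $\eta k$ indices $i\in[k]$, either:
\begin{itemize}
\item $v$ is $(h,t)$-branching in $X_i$; or
\item $X_i\cap Y=\emptyset$.
\end{itemize}
In particular (taking $k=1$ and $X_1=X$), some vertex of $X$ is $(h,t)$-branching in $X$.
\end{lemma}
\begin{proof}
Let $b$ be given by Theorem~\ref{thm:local}. We proceed by induction on $h$, for all $\eta$ at once. For $h=1$ take $C:=b+2$. Theorem~\ref{thm:local} gives $v\in X$ with $\rho(N(v)\cap X)\ge w^2t\ge(w+1)t$. Let $Y$ be obtained from $N(v)\cap X$ by deleting every $X_i$ with $\rho(N(v)\cap X_i)<t$. Then $v$ and $Y$ are as required.

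Now we assume the lemma for $h$ and prove it for $h+1$. Let
\[\eps:=\eta/h,\qquad\ell:=\lceil2/(\eps\eta)\rceil,\qquad\gamma:=\tfrac14\eps\eta(\eps/2)^\ell.\]
Let $C'$ be the constant for $h$ and $\eps/4$. Given $G,w,t$, define
\begin{gather*}
\Lambda:=2^{C'(\log w)^h},\qquad\Gamma_1:=8w^{b+2}\Lambda,\qquad\Gamma_2:=8w(4w)^\ell\Lambda,\qquad\Gamma:=\Gamma_1\Gamma_2,\\
t_0:=4w^2t,\qquad p:=\lceil\gamma^{-1}\log w\rceil.
\end{gather*}
Since $\log w\ge1$, there exists $C$ depending only on $T,h,\eta$ with $2^{C(\log w)^{h+1}}t\ge\Gamma^{p+1}t_0$. So let $\rho(X)\ge\Gamma^{p+1}t_0$, and suppose that the conclusion for $h+1$ fails for $X_1,\ldots,X_k$. Write $\Sigma_i(v)$ for $\Sigma_{h+1,t}(v,X_i)$. We use our supposition in the following form.

\begin{claim}\label{claim:fail}
Let $Q,Y_0\subseteq X$ with $Q\ne\emptyset$, and let $\rho(Y_0)\ge\sigma\ge2t$. Then there exist $i\in[k]$ and $Q'\subseteq Q$ such that $\rho(X_i\cap Y_0)\ge\sigma/(2w)$, $\abs{Q'}>\eta\abs Q$, and $\rho(\Sigma_i(v))<t$ for all $v\in Q'$.
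\end{claim}
\begin{subproof}
Let $I$ be the set of $i\in[k]$ with $\rho(X_i\cap Y_0)\ge\sigma/(2w)$, and let $Y:=Y_0\setminus\bigcup_{i\notin I}X_i$. Then $\rho(Y)\ge\sigma/2\ge t$. If the claim is false, then for each $i\in I$ at most $\eta\abs Q$ vertices of $Q$ fail to be $(h+1,t)$-branching in $X_i$. By averaging, some $v\in Q$ fails for at most $\eta k$ indices $i\in I$. Then $v$ and $Y$ satisfy the lemma, a contradiction. This proves Claim~\ref{claim:fail}.
\end{subproof}

Next, if a clique is moderately dense to a set of large Hall ratio, then a constant fraction of it is complete to such a set.

\begin{claim}\label{claim:complete}
Let $\tau\ge\Gamma_2t_0$, let $Q\subseteq X$ be a nonempty clique, and let $B\subseteq X\setminus Q$ with $\rho(B)\ge\tau$. Suppose that every vertex of $B$ has at least $\eps\abs Q$ neighbours in $Q$. Then there exist $K\subseteq Q$ and $Y\subseteq B$, complete to each other, with $\abs K\ge\gamma\abs Q$ and $\rho(Y)\ge\tau/\Gamma_2$.
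\end{claim}
\begin{subproof}
Let $j\ge0$ be the largest integer for which there are $Q_1\subseteq Q$ and $B_1\subseteq B$ such that:
\begin{itemize}
\item $\abs{Q_1}\ge(\eps/2)^j\abs Q$ and $\rho(B_1)\ge\sigma:=(4w)^{-j}\tau$; and
\item every vertex of $B_1$ has at least $\delta\abs{Q_1}$ neighbours in $Q_1$, where $\delta:=\eps+j\eps\eta/2$.
\end{itemize}
These conditions can be met with $j=0$, and they force $\delta\le1$. So $j$ exists and $j\le\ell$; in particular $\sigma\ge8w\Lambda t_0$. Let $i$ and $Q'\subseteq Q_1$ be given by Claim~\ref{claim:fail} applied to $Q_1,B_1,\sigma$.

Let $B'$ be the set of vertices of $B_1$ with fewer than $\frac\eps2\abs{Q'}$ neighbours in $Q'$, and let $Q_2:=Q_1\setminus Q'$. Every vertex of $B'$ has at least
\[\delta\abs{Q_1}-\tfrac\eps2\abs{Q'}=\delta\abs{Q_2}+(\delta-\tfrac\eps2)\abs{Q'}\ge(\delta+\tfrac{\eps\eta}2)\abs{Q_2}\]
neighbours in $Q_2$. The left side is also at least $\frac\eps2\abs{Q_1}$, so $\abs{Q_2}\ge\frac\eps2\abs{Q_1}$ if $B'\ne\emptyset$. The maximality of $j$ now implies that $\rho(B')<\sigma/(4w)$. Hence
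\[Z:=(X_i\cap B_1)\setminus\Big(B'\cup\bigcup_{v\in Q'}\Sigma_i(v)\Big)\quad\text{satisfies}\quad\rho(Z)\ge\frac\sigma{4w}-wt\ge\frac\sigma{8w}.\]

Let $t':=\sigma/(8w\Lambda)$; then $t'\ge\tau/\Gamma_2\ge t$. Apply the inductive hypothesis, with $\eps/4$ and $t'$, to $Z$ and its subsets $Z\setminus N[v]$ for $v\in Q'$. We obtain $u\in Z$ and $Y\subseteq Z$ with $\rho(Y)\ge t'$ such that for all but at most $\frac\eps4\abs{Q'}$ vertices $v\in Q'$, either $u$ is $(h,t')$-branching in $Z\setminus N[v]$ or $Y\subseteq N[v]$. If $v\in Q'$ is adjacent to $u$ then the first alternative is impossible, since $u\notin\Sigma_i(v)$. As $u\notin B'$, it has at least $\frac\eps2\abs{Q'}$ neighbours in $Q'$. So at least $\frac\eps4\abs{Q'}\ge\gamma\abs Q$ vertices of $Q'$ are complete to $Y$. This proves Claim~\ref{claim:complete}.
\end{subproof}

For $Z\subseteq X$ with $\rho(Z)\ge t_0$, let $\kappa(Z)$ be the maximum size of a (possibly empty) clique in $Z$ that is complete to a subset of $Z$ of Hall ratio at least $t_0$.

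\begin{claim}\label{claim:drop}
If $Z\subseteq X$ and $\rho(Z)\ge\Gamma t_0$, then there exists $Z'\subseteq Z$ with $\rho(Z')\ge\rho(Z)/\Gamma$ and $\kappa(Z')\le(1-\gamma)\kappa(Z)$.
\end{claim}
\begin{subproof}
Let $\tau:=\rho(Z)/\Gamma_1\ge\Gamma_2t_0$. For $S\subseteq Z$, let $S^+$ be the set of $u\in S$ such that $u$ is $(h,4\tau)$-branching in $S\cap X_i$ for every $i$ with $u\in X_i$. For each $i$, the vertices of $S\cap X_i$ that are not $(h,4\tau)$-branching in $S\cap X_i$ form a set of Hall ratio less than $4\Lambda\tau$, by the last assertion of the lemma for $h$. Hence $\rho(S^+)\ge\rho(S)-4w\Lambda\tau$. Let $S_0:=Z$ and $S_{j+1}:=S_j^+$. For $0\le j\le w$ we have
\[\rho(S_j)\ge(\Gamma_1-4w^2\Lambda)\tau\ge2w^b\tau.\]

For $0\le j\le w$, let $s_j$ be the maximum size of a clique $Q\subseteq S_j$ such that
\[\rho(\{u\in S_j:\abs{N[u]\cap Q}\ge\eps\abs Q\})\ge2\tau.\]
By Theorem~\ref{thm:local}, some clique of size one has this property. Thus $w\ge s_0\ge\cdots\ge s_w\ge1$, and there exists $j<w$ with $s_j=s_{j+1}$. Write $S:=S_j$ and $s:=s_j$.

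Take a clique $Q\subseteq S^+$ of size $s$ as in the definition of $s_{j+1}$. The vertices of $S^+\setminus Q$ with at least $\eps s$ neighbours in $Q$ form a set of Hall ratio at least $2\tau-w\ge\tau$. So Claim~\ref{claim:complete} gives a clique $K\subseteq Q$ with $\abs K\ge\gamma s$ that is complete to some $Z'\subseteq S^+$ with $\rho(Z')\ge\tau/\Gamma_2=\rho(Z)/\Gamma\ge t_0$. Let $K'\subseteq Z'$ be a clique of size $\kappa(Z')$ that is complete to some $Y_0\subseteq Z'$ with $\rho(Y_0)\ge t_0$. Then $Q^*:=K\cup K'$ is a clique in $S$ that is complete to $Y_0$, and so $\abs{Q^*}\le\kappa(Z)$.

We show that $\abs{Q^*}\le s$. Suppose not. Then the definition of $s_j$ gives
\begin{equation}\label{eq:sparse}
\rho(\{u\in S:\abs{N[u]\cap Q^*}\ge\eps\abs{Q^*}\})<2\tau.
\end{equation}
Let $i$ and $Q'\subseteq Q^*$ be given by Claim~\ref{claim:fail} applied to $Q^*,Y_0,t_0$. Since $\rho(X_i\cap Y_0)\ge2wt$, there exists $u\in X_i\cap Y_0$ that belongs to no $\Sigma_i(v)$ with $v\in Q'$. As $u\in S^+$, it is $(h,4\tau)$-branching in $S\cap X_i$. By \eqref{eq:sparse} and Lemma~\ref{lem:survive} (with $2\tau$ in place of $\tau$), for all but at most $h\eps\abs{Q^*}=\eta\abs{Q^*}$ vertices $v\in Q^*$, the vertex $u$ is $(h,t)$-branching in $X_i\setminus N[v]$. Since $\abs{Q'}>\eta\abs{Q^*}$, this holds for some $v\in Q'$. But $u$ is adjacent to $v$, and so $u\in\Sigma_i(v)$, a contradiction.

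Therefore $\abs K\ge\gamma s\ge\gamma\abs{Q^*}$, and
\[\kappa(Z')=\abs{Q^*}-\abs K\le(1-\gamma)\abs{Q^*}\le(1-\gamma)\kappa(Z).\]
This proves Claim~\ref{claim:drop}.
\end{subproof}

Applying Claim~\ref{claim:drop} $p$ times, starting from $X$, we obtain $Z\subseteq X$ with $\rho(Z)\ge\Gamma t_0\ge w^bt_0$ and $\kappa(Z)\le(1-\gamma)^pw<1$. But Theorem~\ref{thm:local} gives $v\in Z$ with $\rho(N(v)\cap Z)\ge t_0$, so $\kappa(Z)\ge1$, a contradiction. This proves Lemma~\ref{lem:branch}.
\end{proof}

\section{Embedding the tree}\label{sec:embed}
In the next three lemmas, $G$ is a graph with $w:=\omega(G)\ge2$, and $q$ is the maximum of $\rho(X)$ over all $X\subseteq V(G)$ with $\omega(X)\le w/2$. Note that $q\ge1$. First we show that few vertices are nearly complete to a given set $Y$ with $\psi(Y)$ large.

\begin{lemma}\label{lem:nonnbr}
Let $Y\subseteq V(G)$ with $\psi(Y)\ge4wq$. Then the set of $u\in V(G)$ with $\abs{Y\setminus N[u]}<\abs Y/(2w)$ has Hall ratio at most $q$.
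\end{lemma}
\begin{proof}
Otherwise this set contains a clique $Q$ with $w/2<\abs Q\le w$. More than half of $Y$ then lies in $Z:=\bigcap_{u\in Q}N[u]$. Since $Z\setminus Q$ is complete to $Q$, it has clique number less than $w/2$, and so $\rho(Z)\le w+q\le2wq$. Hence $\abs Y/2<2wq\,\alpha(Y)$, a contradiction. This proves Lemma~\ref{lem:nonnbr}.
\end{proof}

It follows that few vertices can destroy the branching at a given vertex.

\begin{lemma}\label{lem:robust}
Let $h\ge0$ and $t\ge2q$, and let $v$ be $(h,t)$-branching in $X\subseteq V(G)$. Then the set of $y\in V(G)$ such that $v$ is not $(h,t/(8w))$-branching in $X\setminus N[y]$ has Hall ratio at most $(4w)^hq$.
\end{lemma}
\begin{proof}
We use induction on $h$; for $h=0$ the set is empty. Let $h\ge1$, and suppose that the set has a subset $Y$ with $\psi(Y)>(4w)^hq$. Choose $B\subseteq\Sigma_{h,t}(v,X)$ with $\psi(B)\ge t$. By Lemma~\ref{lem:nonnbr}, all but at most $q\,\alpha(B)\le\abs B/2$ vertices $u\in B$ satisfy $\abs{Y\setminus N[u]}\ge\abs Y/(2w)$.

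Fix such a vertex $u$. It is $(h-1,t)$-branching in $X\setminus N[v]$. By induction, it fails to be $(h-1,t/(8w))$-branching in $(X\setminus N[v])\setminus N[y]$ for at most $(4w)^{h-1}q\,\alpha(Y)\le\abs Y/(4w)$ vertices $y\in Y$. Hence $u\in\Sigma_{h,t/(8w)}(v,X\setminus N[y])$ for at least $\abs Y/(4w)$ vertices $y\in Y$.

By averaging, there exists $y\in Y$ such that $\Sigma_{h,t/(8w)}(v,X\setminus N[y])$ contains at least $\abs B/(8w)$ vertices of $B$. This set has Hall ratio at least $\psi(B)/(8w)\ge t/(8w)$, contrary to $y\in Y$. This proves Lemma~\ref{lem:robust}.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $T$ be a tree with $n$ vertices and radius $r\ge1$. If some vertex of $G$ is $(r,n(8w)^{n+r}q)$-branching in $V(G)$, then $G$ contains a copy of $T$.
\end{lemma}
\begin{proof}
Root $T$ at a centre, and number its vertices $1,\ldots,n$ so that each comes after its parent. Let $h_i$ be $r$ minus the depth of $i$, and let $t_k:=n(8w)^{n+r+1-k}q$. We show by induction on $k\in[n]$ that there is a copy $x_1,\ldots,x_k$ of $T[\{1,\ldots,k\}]$ in $G$ such that each $x_i$ is $(h_i,t_k)$-branching in
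\[X_i^k:=V(G)\setminus\bigcup_{j\in[k]\setminus\{i\}}N[x_j].\]
For $k=1$ this is the hypothesis. Suppose that it holds for some $k<n$, and let $p$ be the parent of $k+1$; then $h_p=h_{k+1}+1\ge1$. The set $\Sigma_{h_p,t_k}(x_p,X_p^k)$ has Hall ratio at least $t_k>k(4w)^rq$. By Lemma~\ref{lem:robust}, it contains a vertex $x_{k+1}$ such that for each $i\in[k]$, the vertex $x_i$ is $(h_i,t_{k+1})$-branching in $X_i^k\setminus N[x_{k+1}]=X_i^{k+1}$. Since $x_{k+1}\in N(x_p)\cap X_p^k$, it differs from $x_1,\ldots,x_k$, and $x_p$ is its only neighbour among them. Also $x_{k+1}$ is $(h_{k+1},t_k)$-branching, and hence $(h_{k+1},t_{k+1})$-branching, in $X_p^k\setminus N[x_p]=X_{k+1}^{k+1}$. This completes the induction and proves Lemma~\ref{lem:embed}.
\end{proof}

We can now prove Theorem~\ref{thm:halve}, and with it Theorems~\ref{thm:frac} and~\ref{thm:ramsey}.

\begin{proof}[Proof of Theorem~\ref{thm:halve}]
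Let $n:=\abs T$, and let $C_0$ be given by Lemma~\ref{lem:branch} with $h=r$ and $\eta=\frac12$. Let $G$ be $T$-free with $w:=\omega(G)\ge2$, let $q$ be as above, and let $t:=n(8w)^{n+r}q$. By Lemma~\ref{lem:embed}, no vertex is $(r,t)$-branching in $V(G)$. So Lemma~\ref{lem:branch} gives
\[\rho(G)<2^{C_0(\log w)^r}\cdot n(8w)^{n+r}q\le2^{C(\log w)^r}q,\]
where $C:=C_0+\log n+4(n+r)$. By the definition of $q$, this proves Theorem~\ref{thm:halve}.
\end{proof}

\end{document}
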